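\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\newcommand{\I}{\mathcal{I}_{d,g,r}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\title{Components and singularities of the Hilbert scheme of smooth curves in Severi's range}
\author{Claude}
\date{Autonomous unpublished manuscript}
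\subjclass[2020]{Primary 14C05; Secondary 14H10, 14H51, 14B12}
\keywords{Hilbert scheme of curves, coverings of curves, Gaussian map, Murphy's law}

\begin{document}

\begin{abstract}
Let $\I$ be the Hilbert scheme of smooth irreducible non-degenerate curves of degree $d$ and genus $g$ in $\PP^r$, and fix $r\ge25$. For $g\ge10r$ and $d>2g-\frac{8(g-1)}{r-1}$ we list all irreducible components of $\I$, find their dimensions and decide which are generically reduced. Apart from the distinguished one, they parametrize double, triple and quadruple coverings. Below this line, each singularity type of finite type over $\mathbb Z$ appears within a bounded distance of it. In particular Murphy's law holds in the range $d\ge g+r$, where Severi expected irreducibility, and $d/g=2-\frac8{r-1}$ is the exact slope at which it sets in.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Write $\I$ for the open subscheme of the Hilbert scheme of $\PP^r$ that parametrizes smooth irreducible non-degenerate complex curves of degree $d$ and genus $g$. Each of its components has dimension at least
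\[
\lambda:=(r+1)d-(r-3)(g-1).
\]
For $r\ge3$ and $d\ge g+r$, the nonspecial curves form a smooth irreducible open set of dimension $\lambda$. Its closure is the \emph{distinguished} component.

Severi asserted that there are no other components in the range $d\ge g+r$. Ein proved this for $r=3,4$ \cite{Ein86,Ein87}, but for large $r$ coverings of $\PP^1$ give counterexamples, see \cite{Har82,MS89,Kee94}. By a theorem of S.~Kim, $\I$ is irreducible for $d>(2-\frac6{r+1})g+O(1)$. From there down to the slope $2-\frac8{r+1}$, reducibility depends on whether $3$ divides $2g-2-d$; see \cite{CIK17} and the summary in \cite[\S1]{CIK22}. Choi, Iliev and Kim also found components parametrizing double coverings of irrational curves \cite{CIK17}. In \cite{CIK18} they placed these curves on cones and proved that the components are generically smooth. Curves on cones have since produced further components, both reduced \cite{FS21} and non-reduced \cite{CIK22,CIK23,CIK25}.

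These examples raise two questions. How far can one give a complete list of the components? And how badly can $\I$ behave in Severi's range? Vakil \cite{Vak06} showed that Hilbert schemes of smooth curves satisfy \emph{Murphy's law}: every singularity type of finite type over $\mathbb Z$ occurs on them. His curves are sections of surfaces by hypersurfaces of large degree, so their ratio $d/g$ is close to $0$. We show that for $r\ge25$ one line in the $(g,d)$-plane governs both questions.

Put $e:=2g-2-d$. A quadruple of integers $\tau=(k,\gamma,h,b)$ with $h\ge1$ and $\gamma,b\ge0$ is an \emph{admissible type} if it satisfies the conditions in one row of the following table and $\eps(\tau)\ge0$.
\[
\begin{array}{c|l|l}
k&\text{conditions}&\eps(\tau)\\ \hline
2& e=4\gamma-4+b,\quad h=\gamma,\quad b\le1& r\gamma+b-2g+2\\
3& e=3(h+\gamma-1),\quad b=0&(r+1)h-2g-2\gamma+4\\
4& e=4(h+\gamma-1)+b&(r+1)h+b-2g-4\gamma+6
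\end{array}
\]

\begin{theoremA}
Assume that
\begin{equation}\label{range}
r\ge25,\qquad g\ge10r,\qquad d>2g-\frac{8(g-1)}{r-1}.
\end{equation}
Then the non-distinguished irreducible components of $\I$ correspond bijectively to the admissible types. Let $\D_\tau$ be the component of type $\tau=(k,\gamma,h,b)$.
\begin{enumerate}
\item[(i)] We have $\dim\D_\tau=\lambda+\eps(\tau)$. A general member $X$ of $\D_\tau$ is a covering $\varphi:X\to Y$ of degree $k$ of a general curve of genus $\gamma$, and
\[
\OO_X(1)\cong\omega_X\otimes\varphi^*A^\vee(-B),\qquad h^1(\OO_X(1))=h^0(A)=h .
\]
Here $B$ is a general effective divisor of degree $b$. If $k=2$ then $A=\omega_Y$, and if $k=3,4$ then $A$ is a general line bundle of degree $h+\gamma-1$.
\item[(ii)] $\D_\tau$ is generically smooth if $b=0$ and generically non-reduced if $b>0$.
\item[(iii)] No point of $\I$ lies on more than six generically smooth components.
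\end{enumerate}
\end{theoremA}

\begin{theoremB}
Fix $r\ge25$ and a singularity type of finite type over $\mathbb Z$. There is a constant $c_0$ such that this singularity type occurs on $\I$ whenever
\[
\frac{8g}{5}+c_0\ \le\ d\ \le\ 2g-\frac{8g}{r-1}-c_0\qquad\text{and}\qquad d\equiv2g+2\pmod4 .
\]
\end{theoremB}

Consequently, for fixed $r\ge25$, the schemes $\I$ with $d\ge\alpha g$ satisfy Murphy's law if $\alpha<2-\frac8{r-1}$ and do not satisfy it if $\alpha>2-\frac8{r-1}$; see Corollary \ref{threshold}. Theorem A also identifies, in the range \eqref{range}, all components of the expected dimension, which is question (A) of \cite{Kee26}. The types with $k=2$ are the families of Choi, Iliev and Kim, and the types with $\gamma=0$ are families of $k$-gonal curves of the kind studied in \cite{MS89,Kee94,Kee26}.

In section \ref{S2} we explain the idea of the constructions and build the families that appear in Theorem A. Section \ref{S3} contains a surjectivity theorem for Gaussian maps restricted to a fixed number of general sections, on which both theorems depend. Theorem A is proved in section \ref{S4} and Theorem B in section \ref{S5}.

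The ground field is $\CC$, and curves are smooth, connected and projective unless they arise as images of maps. As in \cite{Vak06}, a \emph{singularity type} is a class of pointed schemes under the equivalence relation generated by smooth morphisms, and types over $\mathbb Z$ are considered after base change to $\CC$. By Artin approximation, two germs of finite type have the same type if their complete local rings become isomorphic after adjoining power series variables. So types can be compared by smooth morphisms of deformation functors. We refer to \cite{ACGH,ACG} for curves and to \cite{Ser06} for deformation theory.

\section{Motivation and preliminary results}\label{S2}

For $[X]\in\I$ we write
\[
L=\OO_X(1),\qquad M=\omega_X\otimes L^\vee,\qquad h=h^0(M),
\]
so that $\deg M=e$. Let $\mathcal H$ be a component, and suppose that the pairs $(X,M)$ given by its general points depend on $4g-3-c$ moduli. An embedding is given by $r+1$ sections of $L$ up to a scalar. Hence $\dim\mathcal H\le\lambda+(r+1)h-c$, and therefore
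\begin{equation}\label{basic}
(r+1)h\ge c .
\end{equation}
When $e$ is small this forces $|M|$ to be empty or composed with a covering. This way of arguing with the residual series is classical, see \cite{Har82,Kee94,CIK17}. A second constraint comes from the Riemann--Roch theorem:
\begin{equation}\label{va}
L\text{ is very ample}\iff h^0(M(D))=h\ \text{ for all effective $D$ of degree }2 .
\end{equation}

Suppose that $\varphi:X\to Y$ is a double covering of a curve of genus $\gamma$. Then $\varphi_*\OO_X=\OO_Y\oplus E^\vee$ with $\deg E=g-2\gamma+1$, and $\omega_X=\varphi^*(\omega_Y\otimes E)$. Let $y\in H^0(\varphi^*E)$ define the ramification divisor. If $M=\varphi^*A$ and $\Lambda=\omega_Y\otimes A^\vee$, then
\begin{equation}\label{double}
L=\varphi^*(\Lambda\otimes E),\qquad H^i(X,L)=y\,H^i(Y,\Lambda)\oplus H^i(Y,\Lambda\otimes E).
\end{equation}
An embedding by sections $yx_i+\sigma_i$ places $X$ on a scroll with directrix $(x_0:\dots:x_r)$. For $\Lambda=\OO_Y$ the directrix is a point, and the scroll is one of the cones of \cite{CIK18}. To prove Theorem B we will replace the vertex by a curve at which the Hilbert scheme has a prescribed singularity.

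We use the following standard facts.

\begin{enumerate}
\item[(F1)] \emph{Castelnuovo's bound} \cite{Har82}. An integral non-degenerate curve of degree $a$ in $\PP^n$, $n\ge2$, has arithmetic genus at most $\sum_{i\ge1}\max\{0,\,a-1-i(n-1)\}$.
\item[(F2)] \emph{The Castelnuovo--Severi inequality.} If $X\to Y_i$ has degree $k_i$ for $i=1,2$, and $\CC(Y_1)$ and $\CC(Y_2)$ generate $\CC(X)$, then
\[
g(X)\le k_1g(Y_1)+k_2g(Y_2)+(k_1-1)(k_2-1).
\]
\item[(F3)] \emph{Hurwitz spaces.} The coverings $X\to Y$ of degree $k$ with $g(X)=g\ge2$ and $g(Y)=\gamma$ form a smooth stack of dimension $2g-2-(2k-3)(\gamma-1)$, in which the simply branched coverings are dense. Call a covering \emph{primitive} if it does not factor through a nontrivial \'etale covering of $Y$. If the branch divisor has degree at least $2k$, the primitive coverings form exactly one connected component \cite{BE84,GK87}. A simply branched primitive covering has no intermediate covering.
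\end{enumerate}

Next we describe the tangent space. For a line bundle $L$, let $P^1(L)$ be its bundle of first jets, an extension of $L$ by $\omega\otimes L$. Let $j(s)$ be the jet of a section $s$; locally $j(s)=(s,s')$. For $s=(s_0,\dots,s_r)\in H^0(L)^{r+1}$ put
\[
\mu_s:H^0(M)^{r+1}\to H^0(P^1(L)\otimes M),\qquad (t_i)\mapsto\sum j(s_i)\otimes t_i .
\]
If $s$ is an embedding, then $N_{X/\PP^r}^\vee\otimes L$ is the kernel of $\OO_X^{r+1}\to P^1(L)$. Thus $\ker\mu_s$ is dual to $H^1(N_{X/\PP^r})$, and
\begin{equation}\label{tangent}
h^0(N_{X/\PP^r})=\lambda+(r+1)h-\rk\mu_s .
\end{equation}
The equations $\sum s_it_i=\sum s_i't_i=0$ are equivalent to $\sum s_it_i=\sum s_it_i'=0$. So if $M=\varphi^*A$ for a covering $\varphi:X\to Y$, and $h^0(M)=h^0(A)$, then $\mu_s$ has the same kernel as
\begin{equation}\label{nu}
\nu_s:H^0(A)^{r+1}\to H^0(Y,\varphi_*L\otimes P^1(A)),\qquad(t_i)\mapsto\sum s_i\otimes j(t_i).
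\end{equation}

In the rest of this section and in section \ref{S4} we assume \eqref{range}. We also assume $e\ge0$, since otherwise all curves are nonspecial and no type is admissible. Then
\begin{equation}\label{ineq}
(r-1)(e+2)<8(g-1),\qquad\text{and hence}\qquad g\ge3e+8\quad\text{and}\quad d\ge g+r .
\end{equation}

\begin{lemma}\label{num}
Let $h$ be an integer with $(r+1)h\ge2g-6-e$. Then $h\ge16$, and no curve of genus $g$ has a linear series of degree at most $e+2$ and dimension at least $h-1$ that maps it birationally onto its image.
\end{lemma}

\begin{proof}
We have $(r+1)h\ge(5g-10)/3\ge(50r-10)/3>15(r+1)$, so $h\ge16$. By \eqref{ineq}, $(r-5)(e+2)<4(r+1)h+8$. Therefore $e+1<\frac{26}5h\le7(h-2)$. If such a series existed, (F1) would give
\[
g\le(e+1)\sum_{i=1}^6\Bigl(1-\frac i7\Bigr)=3(e+1),
\]
contrary to \eqref{ineq}.
\end{proof}

\begin{lemma}\label{types}
If $(k,\gamma,h,b)$ is admissible, then $h$ satisfies the hypothesis of Lemma \ref{num}, and $k\gamma\le e$. Moreover $h\ge2\gamma$ if $k=3$, and $h>6\gamma$ if $k=4$.
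\end{lemma}

\begin{proof}
The first claim follows from $\eps\ge0$ and $b\le e$. Then $h\ge16$, and $k\gamma\le e$ is clear from the table. For $k=3$, the inequalities $\eps\ge0$ and \eqref{ineq} give
\[
4(r+1)h+8>(r-1)(3h+3\gamma-1).
\]
As $r\ge25$, this yields $9\gamma<4h+4$, so $2\gamma\le h$. For $k=4$ they give $2h+4>(r-1)(\gamma-\frac12)$. Hence $h>12\gamma-8$, and with $h\ge16$ we get $h>6\gamma$.
\end{proof}

Let $\tau$ be admissible. Consider the triples $(\varphi,A,B)$ with the following properties:
\begin{itemize}
\item $\varphi:X\to Y$ is a primitive covering of degree $k$, with $g(X)=g$ and $g(Y)=\gamma$;
\item $A=\omega_Y$ if $k=2$, and $A$ is nonspecial of degree $h+\gamma-1$ if $k=3,4$;
\item $B$ is an effective divisor of degree $b$ on $X$, and $M:=\varphi^*A(B)$ has $h^0(M)=h$.
\end{itemize}
Let $\mathcal S_\tau$ be the space of such triples together with $r+1$ sections of $L:=\omega_X\otimes M^\vee$. Let $\F_\tau\subset\I$ be the set of curves obtained from the points of $\mathcal S_\tau$ that define non-degenerate embeddings, and let $\D_\tau$ be its closure in $\I$.

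The covering is automatically primitive once the other conditions hold. For $k=2$ this is because $\varphi$ is ramified. For $k=3,4$, the pull-back of $A$ to an \'etale covering of degree $n$ has at least $nh$ sections.

\begin{prop}\label{family}
The space $\mathcal S_\tau$ is irreducible, and $\F_\tau$ is non-empty and irreducible of dimension $\lambda+\eps(\tau)$. A general member of $\F_\tau$ determines $\tau$.
\end{prop}

\begin{proof}
Since $h^0(\varphi^*A(B))\ge h$ always holds, equality is an open condition. By (F3) the triples therefore form an open subset of an irreducible space, and $\mathcal S_\tau$ is a vector bundle over it.

Choose $\varphi$, $A$ and $B$ general. Then $A$ is very ample, $\varphi$ has no intermediate covering, and the points of $B$ lie in distinct fibres. Let $D$ be effective of degree $2$. The ratios of sections of $M(D)$ generate a field containing $\CC(Y)$. This field is not $\CC(X)$, by Lemma \ref{num}, so it equals $\CC(Y)$. Hence
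\[
H^0(M(D))=H^0(A(\bar D)),
\]
where $\bar D$ is the largest divisor on $Y$ with $\varphi^*\bar D\le B+D$. If $k=3,4$, then $\bar D=0$. If $k=2$, then $\deg\bar D\le1$ and $h^0(\omega_Y(\bar D))=\gamma$. In all cases $h^0(M(D))=h^0(M)=h$, so $L$ is very ample by \eqref{va}. As $h^0(L)\ge r+1$, the set $\F_\tau$ is non-empty.

For a general triple, $B$ is the base locus of $|M|$, and the moving part gives $\varphi$ and $A$. This proves the last claim. It also shows, by (F3), that the pairs $(X,M)$ depend on exactly $4g-3-c(\tau)$ moduli, where
\begin{equation}\label{ctau}
c(\tau)=\begin{cases}2g-2+\gamma-b&\text{if }k=2,\\ 2g-2+(2k-4)(\gamma-1)-b&\text{if }k=3,4.\end{cases}
\end{equation}
Thus $\dim\F_\tau=\lambda+(r+1)h-c(\tau)=\lambda+\eps(\tau)$.
\end{proof}

\section{The Gaussian map on a fixed number of sections}\label{S3}

The map \eqref{nu} combines the multiplication map with the Gaussian map of Wahl \cite{Wah90}. For $A=\omega_Y$, its restriction to general sections is studied in \cite[Proposition 7]{CIK18}, under the assumption that there are at least $\gamma$ of them. Here the number of sections must stay fixed while $\gamma$ grows. We reduce the problem to a bound on the ramification of subseries of $|A|$.

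Let $A$ be a line bundle of degree $a$ on a curve $Y$ of genus $\gamma$, with $h=h^0(A)\ge3$. Let $U\subset H^0(A)$ be a subspace of dimension at least $2$. The jets of the sections in $U$ generate a subsheaf $\J_U\subset P^1(A)$ of rank $2$. Let $\ell(U)$ be its colength. If $a_0(p)<a_1(p)$ are the two smallest vanishing orders of $U$ at $p$, then
\[
\ell(U)=\sum_{p\in Y}\bigl(a_0(p)+a_1(p)-1\bigr).
\]
We say that $A$ has \emph{property} $(T_C)$ if $\ell(U)\le C\cdot\codim U$ for all such $U$.

\begin{lemma}\label{ell}
Let $U$ have dimension $u\ge2$ and codimension $m$. Put $\kappa=2a-3h+4-\gamma$.
\begin{enumerate}
\item[(a)] We have $\ell(U)\le2m+4\gamma$.
\item[(b)] Suppose that $a-1\le3(u-2)$. Then the map defined by $U$ has degree at most $2$ onto its image. If it is birational, then $\ell(U)\le\max\{2m,\,3m+\kappa\}$.
\item[(c)] Suppose that every effective divisor $\Gamma$ of degree at most $6m+2$ imposes at least $\frac23\deg\Gamma$ conditions on $H^0(A)$. Then $\ell(U)\le6m$.
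\end{enumerate}
\end{lemma}

\begin{proof}
By the Riemann--Roch theorem, $a-u+1\le m+\gamma$.

(a) The Wronskians of pairs of elements of $U$ are sections of $\det\J_U$. They attain $2u-3$ different vanishing orders at a general point, so $\deg\J_U\ge2u-4$. As $\deg P^1(A)=2a+2\gamma-2$, we get $\ell(U)\le2(a-u+1)+2\gamma\le2m+4\gamma$.

(b) The degree of the map is at most $a/(u-1)<3$. Assume that it is birational. Let $q$ be the degree of the base locus and $p_a$ the arithmetic genus of the image. A branch of multiplicity $n$ contributes at least $n-1$ to $p_a-\gamma$, so $\ell(U)\le2q+p_a-\gamma$. By (F1),
\[
p_a\le(a-q)-u+1\qquad\text{or}\qquad p_a\le2(a-q)-3u+4 .
\]
In the first case $q+p_a-\gamma\le m$, and so $\ell(U)\le2m$. In the second case $\ell(U)\le3m+\kappa$.

(c) Suppose that $\ell(U)>6m$. Since $\ell(U)\le2\sum(a_1(p)-1)$, there is an effective divisor $\Delta\le\sum(a_1(p)-1)p$ of degree $3m+1$. Let $n\le3m+1$ be the number of points in its support, and put $\Gamma=\Delta+\Delta_{\rm red}$. Then $\Gamma\le\sum a_1(p)p$, so $\Gamma$ imposes at most $n$ conditions on $U$, and at most $m+n$ on $H^0(A)$. Hence $\frac23(3m+1+n)\le m+n$. This means $n\ge3m+2$, a contradiction.
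\end{proof}

We will use the following consequence of (F2). Fix a curve $Z$ and an integer $n$.
\begin{equation}\label{CS}
\parbox{0.85\textwidth}{If $\psi:Y\to Z$ has degree $3$ and $g(Y)$ is large enough, then every rational function of degree at most $n$ on $Y$ comes from $Z$.}
\end{equation}

\begin{lemma}\label{TC}
\begin{enumerate}
\item[(a)] If $Y$ is general and $A$ is nonspecial with $h\ge\max\{16,2\gamma\}$, then $A$ has property $(T_7)$.
\item[(b)] If $Y$ is general and $\gamma\ge16$, then $\omega_Y$ has property $(T_{17})$.
\item[(c)] Fix a curve $Z\subset\PP^r$. If $\psi:Y\to Z$ has degree $3$ and $\gamma$ is large enough, then $A=\omega_Y\otimes\psi^*\OO_Z(-1)$ has property $(T_{17})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{ell}(a), we may assume $m<4\gamma/5$ in (a), and $m<4\gamma/15$ in (b) and (c).

(a) We have $\gamma+3m+4\le\frac{17}{10}h+4\le2h$, which says that $a-1\le3(u-2)$. The map defined by $U$ does not have degree $2$. Indeed, for $\gamma\ge3$ the curve $Y$ has no involution, and for $\gamma\le2$ we have $m\le1$ and $a<2(u-1)$. Since $\kappa=\gamma+2-h<0$, Lemma \ref{ell}(b) gives $\ell(U)\le3m$.

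(b) The same argument applies, because $\gamma\ge3m+3$ and $\kappa=0$.

(c) Put $\Lambda=\psi^*\OO_Z(1)$ and $\delta=\deg\Lambda$; this number does not depend on $Y$. We have $a=2\gamma-2-\delta$ and $h\ge\gamma-\delta$, so $\kappa\le\delta$ and $u>\frac{11}{15}\gamma-\delta$. Thus $a-1\le3(u-2)$ for large $\gamma$.

Suppose that the map defined by $U$ has degree $2$. Its image has degree at most $\gamma-1$, so by (F1) its genus $\gamma'$ is at most $\gamma-u<\frac4{15}\gamma+\delta$. But (F2) gives $\gamma\le2\gamma'+3g(Z)+2$, which is false for large $\gamma$. So the map is birational and $\ell(U)\le3m+\delta$. This settles the case $m\ge\delta$.

Let $m<\delta$, and let $\Gamma$ be effective of degree at most $6\delta$. Let $\bar\Gamma$ be the largest divisor on $Z$ with $\psi^*\bar\Gamma\le\Gamma$. By \eqref{CS},
\[
h^0(\Lambda(\Gamma))=h^0(\OO_Z(1)(\bar\Gamma))\le h^0(\Lambda)+\tfrac13\deg\Gamma .
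\]
By the Riemann--Roch theorem, $\Gamma$ imposes at least $\frac23\deg\Gamma$ conditions on $H^0(A)$. Now Lemma \ref{ell}(c) applies.
\end{proof}

\begin{prop}\label{gauss}
Suppose that $A$ has property $(T_C)$. Let $F$ be a direct sum of $\rho$ line bundles on $Y$, each of degree at least $2a+4\gamma-3$. Let $K\subset H^0(A)^n$ be a subspace that contains at least $3+\rho C$ of the $n$ direct summands. Assume that
\[
h^0(F)\ge h-1+n\qquad\text{and}\qquad\dim K\ge\chi(F\otimes P^1(A)).
\]
Then for general $\sigma\in H^0(F)^n$ the map
\[
\nu_\sigma:K\to T:=H^0(F\otimes P^1(A)),\qquad(t_i)\mapsto\sum\sigma_i\otimes j(t_i),
\]
is surjective. Its rank is $\chi(F\otimes P^1(A))$.
\end{prop}

\begin{proof}
For degree reasons $H^1(F\otimes P^1(A))=0$, so $\dim T=\chi(F\otimes P^1(A))\le\dim K$. For $W\subset H^0(F)$ and $U\subset H^0(A)$, let $W\cdot U\subset T$ be the span of the elements $s\otimes j(t)$ with $s\in W$ and $t\in U$.

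\emph{Step 1. If $W$ and $U$ both have codimension $m\le h-2$, then $W\cdot U$ has codimension at most $(3+\rho C)m$ in $T$.}

The bundle $\J_U$ has rank $2$ on a curve, so it is generated by a subspace $U_0\subset U$ of dimension at most $3$. The kernel of $U_0\otimes\OO_Y\to\J_U$ is either zero or $(\det\J_U)^\vee$. Since $\deg\J_U\le2a+2\gamma-2$, we have $H^1(F\otimes(\det\J_U)^\vee)=0$. Thus $H^0(F)\cdot U_0=H^0(F\otimes\J_U)$. This space has codimension at most $\rho\,\ell(U)\le\rho Cm$ in $T$, and $W\cdot U_0$ has codimension at most $3m$ in it.

\emph{Step 2. Functionals of given rank.}

Let $\Sigma_m$ be the cone of nonzero $w\in T^\vee$ for which the bilinear form $w(s\otimes j(t))$ on $H^0(F)\times H^0(A)$ has rank $m$. Let $W$ and $U$ be the two kernels of this form; both have codimension $m$. By the usual description of tangent spaces to determinantal varieties, every tangent vector to $\Sigma_m$ at $w$ annihilates $W\cdot U$. If $m=h-1$, then $\dim W\cdot U=\dim W\ge n$. Together with Step 1 this gives
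\[
\dim\Sigma_m\le\begin{cases}(3+\rho C)m&\text{if }m\le h-2,\\ \dim K-n(h-m)&\text{if }m\in\{h-1,h\}.\end{cases}
\]
In particular the cone $\Sigma_0$ is empty.

\emph{Step 3. An incidence count.}

Fix $w\in\Sigma_m$. The form maps $H^0(F)$ onto $(H^0(A)/U)^\vee$. Hence the number of independent linear conditions that $w\circ\nu_\sigma=0$ imposes on $\sigma$ equals the dimension of the image of $K$ in $(H^0(A)/U)^n$. This dimension is at least $(3+\rho C)m$, and also at least $\dim K-n(h-m)$. By Step 2 it exceeds $\dim\PP(\Sigma_m)$. So the pairs $([w],\sigma)$ with $w\circ\nu_\sigma=0$ form a variety of dimension less than $\dim H^0(F)^n$, and for general $\sigma$ there is no such $w$.
\end{proof}

\section{Proof of Theorem A}\label{S4}

We begin by showing that the list is complete.

\begin{prop}\label{complete}
Every non-distinguished component $\mathcal H$ of $\I$ equals $\D_\tau$ for some admissible type $\tau$.
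\end{prop}

\begin{proof}
Let $[X]\in\mathcal H$ be general, so that $h\ge1$, and let $c$ be as in \eqref{basic}. If $h=1$, then $c\ge g-e>r+1$, contrary to \eqref{basic}. So $h\ge2$.

Let $B$ be the base divisor of $|M|$, of degree $b$. Let $Y$ be the normalization of the image of $X$ in $\PP^{h-1}$, let $\gamma$ be its genus, and let $k$ be the degree of $\varphi:X\to Y$. Then $M=\varphi^*A(B)$, where $h^0(A)=h$ and $|A|$ maps $Y$ birationally onto its image. With $a=\deg A$ we have $e=ka+b$ and $a\ge h-1$.

Suppose that $k=1$. Then $h\ge3$. Birational plane models of degree $e-b$ and genus $g$ depend on at most $3(e-b)+g-9$ moduli \cite[Ch.~XXI, Theorem 10.1]{ACG}. So $c\ge3g+6-3e\ge2g-6-e$, and Lemma \ref{num} gives a contradiction.

Thus $k\ge2$. By (F3), allowing $\gamma$ moduli for $A$ and $b$ for $B$,
\begin{equation}\label{cbound}
(r+1)h\ge c\ge2g-2+(2k-4)(\gamma-1)-b\ge2g+2-2k-b .
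\end{equation}
If $h=2$, the right side is at least $2g+2-2e>2(r+1)$, which is impossible. So $h\ge3$ and $2k+b\le e$. Now Lemma \ref{num} gives $h\ge16$.

\emph{The case $k\ge5$.} By \eqref{cbound},
\[
(r-1)(e+2)-8(g-1)\ge(r-1)\bigl(k(h-1)+b+2\bigr)-4(r+1)h-8k-4b+16 .
\]
The right side increases with $k$ and $b$. For $k=5$ and $b=0$ it equals $(r-9)(h-3)-48>0$. This contradicts \eqref{ineq}.

\emph{The case $k=3,4$.} If $A$ is special, then $\gamma\ge1$, and $a\ge2h-2$ by Clifford's theorem. By \eqref{cbound},
\[
(r-1)(e+2)\ge(r-1)(6h-4+b)\ge4(r+1)h+4b\ge8(g-1),
\]
contrary to \eqref{ineq}. So $A$ is nonspecial and $a=h+\gamma-1$. Suppose that $k=3$ and that $p$ is a point of $B$. For $D=\varphi^*\varphi(p)-p$ we get $h^0(M(D))\ge h^0(A(\varphi(p)))=h+1$, contrary to \eqref{va}. So $b=0$ if $k=3$.

\emph{The case $k=2$.} Applying \eqref{va} to the fibres of $\varphi$ gives $h^0(A(q))=h^0(A)$ for all $q\in Y$. Thus $\Lambda=\omega_Y\otimes A^\vee$ is globally generated. Put $\delta=\deg\Lambda$ and $i=h^0(\Lambda)$, so that $h=\gamma-1-\delta+i$.

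Suppose that $i\ge2$. By (F3), base point free pencils of degree $\delta$ on curves of genus $\gamma$ depend on $2\gamma+2\delta-5$ moduli. So the pairs $(Y,\Lambda)$ depend on at most $2\gamma+2\delta-5-2(i-2)$ moduli. Adding $2g+2-4\gamma$ for the branch points and $b$ for $B$, we find $c\ge2g-2+2h-b$. By \eqref{basic}, $(r-1)h+b\ge2g-2$. The series $|A|$ is special, birational and not canonical, so $a\ge2h-1$ by Clifford's theorem. Therefore
\[
(r-1)(e+2)\ge(r-1)(4h+b)\ge8(g-1),
\]
contrary to \eqref{ineq}.

Hence $i=1$, so $\Lambda=\OO_Y$ and $A=\omega_Y$. Suppose that $p_1+p_2\le B$. Put $q_l=\varphi(p_l)$ and $D=\varphi^*(q_1+q_2)-p_1-p_2$. Then $h^0(M(D))\ge h^0(\omega_Y(q_1+q_2))=h+1$, contrary to \eqref{va}. So $b\le1$.

We have shown that $\tau=(k,\gamma,h,b)$ satisfies the conditions in one row of the table. Counting the moduli of $(\varphi,A,B)$ gives $c\ge c(\tau)$, with $c(\tau)$ as in \eqref{ctau}. So $\eps(\tau)=(r+1)h-c(\tau)\ge0$ by \eqref{basic}. Thus $\tau$ is admissible and $\mathcal H\subset\D_\tau$. Equality holds because $\D_\tau$ is irreducible.
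\end{proof}

\begin{prop}\label{smooth}
If $\tau$ is admissible and $b=0$, then $\D_\tau$ is a generically smooth component of $\I$.
\end{prop}

\begin{proof}
By \eqref{tangent} and Proposition \ref{family}, it suffices to show that $\rk\nu_s\ge c(\tau)$ at a general point of $\mathcal S_\tau$. Since $\mathcal S_\tau$ is irreducible and the rank is lower semicontinuous, it is enough to find one such point. Take $Y$ general.

Let $k=2$. By \eqref{double}, $\varphi_*L=y\,\OO_Y\oplus E$. By \eqref{ineq}, $\deg E\ge10\gamma-3$ and $h^0(E)=d-g+\gamma\ge\gamma+r$. Moreover
\[
\chi(E\otimes P^1(\omega_Y))=2g-2\le r\gamma .
\]
By Lemma \ref{TC}(b), Proposition \ref{gauss} applies with $F=E$, $C=17$ and $K=H^0(\omega_Y)^r$. Take $s_0=y$ and general $s_1,\dots,s_r\in H^0(E)$. Then $\rk\nu_s=\gamma+(2g-2)=c(\tau)$.

Let $k=3,4$, and let $A$ be nonspecial of degree $a=h+\gamma-1$. Choose a direct sum $\E$ of $k-1$ line bundles, of total degree $g-1-k(\gamma-1)$, whose degrees differ by at most one. Let $n$ be the smallest of these degrees. By \eqref{ineq}, $g\ge3ka+8$. By Lemma \ref{types}, $a\ge3\gamma-1$ if $k=3$ and $a\ge7\gamma$ if $k=4$. In both cases it follows that
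\[
n\ge3a+2\gamma-1\ge4\gamma+3 .
\]

For $k=3$, the summands of $\Sym^3\E\otimes(\det\E)^\vee$ have degree at least $n-1\ge2\gamma$. For $k=4$, choose a sum $\mathcal G$ of two line bundles whose degrees differ by at most one, with $\det\mathcal G=\det\E$. Then the summands of $\Sym^2\E\otimes\mathcal G^\vee$ have degree at least $(n-3)/2\ge2\gamma$. So these bundles are globally generated. By the Bertini theorems of Casnati and Ekedahl \cite[Theorems 3.6 and 4.5]{CE96}, a general section defines a smooth covering $\varphi:X\to Y$ of degree $k$ with $\varphi_*\OO_X=\OO_Y\oplus\E^\vee$. The curve $X$ is connected of genus $g$, and $h^0(\varphi^*A)=h$ because $n>a$.

We have $\varphi_*L=(\omega_Y\otimes A^\vee)\oplus F$, where $F=\omega_Y\otimes A^\vee\otimes\E$. The summands of $F$ have degree at least $2a+4\gamma-3$, and $h^0(F)=h^0(L)\ge h+r+1$. Finally
\[
\chi(F\otimes P^1(A))=2\deg\E+4(k-1)(\gamma-1)=c(\tau)\le(r+1)h .
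\]
By Lemma \ref{TC}(a), Proposition \ref{gauss} applies with $C=7$, $\rho=k-1$ and $K=H^0(A)^{r+1}$, since $3+7\rho\le24$. It gives $\rk\nu_s=c(\tau)$ for general $s$.
\end{proof}

For the remaining types we need to know how coverings specialize.

\begin{lemma}\label{limit}
Let $[X]$ be any point of $\D_\tau$. If $\gamma=0$, then $X$ has a map of degree at most $k$ onto $\PP^1$. If $\gamma>0$, then there is a covering $\varphi:X\to Y$ of degree $k$ with $g(Y)=\gamma$ such that $M=\varphi^*A(B)$, where $A$ is a line bundle on $Y$ and $B$ is effective of degree $b$.
\end{lemma}

\begin{proof}
The curve $X$ is the special fibre of a smooth family over a discrete valuation ring whose generic fibre lies in $\F_\tau$. After a finite extension, the triple $(\varphi,A,B)$ is defined over the fraction field. For $\gamma=0$ use the semicontinuity of gonality. For $\gamma>0$ use \cite[Corollary 4.10]{LL99}: a curve of positive genus covered by a curve with good reduction has good reduction, and the covering extends to a finite morphism of the smooth models. The line bundle $A$ and the divisor $B$ then extend as well.
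\end{proof}

By Lemma \ref{types} and \eqref{ineq}, any two admissible types satisfy
\begin{equation}\label{two}
k\gamma+k'\gamma'+(k-1)(k'-1)\le2e+9<g .
\end{equation}
So by (F2), two coverings of the kinds in Lemma \ref{limit} never generate $\CC(X)$.

\begin{prop}\label{nonred}
If $\tau$ is admissible and $b>0$, then $\D_\tau$ is a generically non-reduced component of $\I$.
\end{prop}

\begin{proof}
Here $k=2$ or $k=4$. The set $\D_\tau$ has dimension at least $\lambda$ and consists of special curves, so it is not contained in the distinguished component. By Proposition \ref{complete} it lies in a component $\D_{\tau'}$, where $\tau'=(k',\gamma',h',b')$.

Let $[X]\in\F_\tau$ be general, with covering $\varphi:X\to Y$, and let $\varphi'$ be the map given by Lemma \ref{limit} for $\tau'$. Since $\varphi$ has no intermediate covering, \eqref{two} shows that $\varphi'$ factors through $\varphi$. If $k=2$, then $Y$ has no involution, so $\varphi'=\varphi$. Thus $\gamma'=\gamma>0$ and $k'=2$, whence $\tau'=\tau$. If $k=4$, then $k'=4$ and $\gamma'=\gamma$. In this case
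\[
\eps(\tau)=(r-3)h-8\gamma+e-2g+10 .
\]
So $\eps(\tau')\ge\eps(\tau)$ gives $h'\ge h$, while semicontinuity gives $h'\le h$. Again $\tau'=\tau$. Therefore $\D_\tau$ is a component.

Suppose that it is generically reduced. By generic smoothness, at a general point the image of $H^0(N_{X/\PP^r})\to H^1(T_X)$ lies in the subspace $T_\varphi$ coming from deformations of $\varphi$. By (F3), $\dim T_\varphi\le2g+3<3g-3$. The Schiffer variations $\theta_p\in H^0(\omega_X^2)^\vee$, given by evaluation at the points $p\in X$, span $H^1(T_X)$. As $B$ is general and $T_\varphi$ does not depend on $B$, we have $\theta_p\notin T_\varphi$ for $p\in B$.

On the other hand, the image of $H^0(N_{X/\PP^r})$ is the annihilator of the image of
\[
H^0(\Omega_{\PP^r}|_X\otimes\omega_X)\to H^0(\omega_X^2).
\]
By the Euler sequence, the latter image consists of the forms $\sum t_i\,ds_i$ with $t_i\in H^0(M)$ and $\sum s_it_i=0$. They all vanish at $p\in B$, because the $t_i$ do. So $\theta_p$ lies in the image of $H^0(N_{X/\PP^r})$, a contradiction.
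\end{proof}

\begin{proof}[\bf Proof of Theorem A]
The bijection and statements (i) and (ii) follow from Propositions \ref{family}, \ref{complete}, \ref{smooth} and \ref{nonred}.

For (iii), note that at most one admissible type has $k=2$, and that a type with $b=0$ is determined by $k$ and $\gamma$. So it suffices to show, for $k=3$ and for $k=4$, that no point $[X]$ lies on two components with this $k$, with $b=0$, and with genera $\gamma_1>\gamma_2>0$. The count is then at most $1+1+2+2=6$, including the distinguished component.

Suppose that such a point exists, and let $\varphi_i:X\to Y_i$ be given by Lemma \ref{limit}. By \eqref{two}, the fields $\CC(Y_i)$ generate a proper subfield $\CC(Y)$ of $\CC(X)$. They are distinct, so $k=4$, and the maps $\pi:X\to Y$ and $Y\to Y_i$ all have degree $2$. By (F2), $g(Y)<4\gamma_1$. Now $M=\pi^*A'$, where $A'$ is pulled back from $Y_1$. By Lemma \ref{types}, $\deg A'\ge14\gamma_1$, so $A'$ is nonspecial. By \eqref{double}, all sections of $L$ then come from $Y$. Hence $L$ is not very ample, a contradiction.
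\end{proof}

\begin{remark}\rm
Take $(d,g,r)=(1674,1000,25)$, so that $e=324$. There is one admissible type with $k=2$; it has $\gamma=82$ and $b=0$. There are thirty with $k=3$, given by $0\le\gamma\le29$. There are twenty with $k=4$, given by $b=4i$ and $30\gamma+22i\le138$. So $\mathcal I_{1674,1000,25}$ has exactly $52$ components, of which exactly $15$ are generically non-reduced.
\end{remark}

\begin{remark}\rm
For $k=2$ and $b=0$, generic smoothness was proved in \cite{CIK18} when $r\ge\gamma\ge10$. For $k=2$ and $b=1$, non-reducedness was proved in \cite{CIK22} for the linearly normal curves. Proposition \ref{nonred} shows that in the range \eqref{range} their projections also fill non-reduced components; compare the question raised in \cite[\S5]{CIK25}.
\end{remark}

\section{Proof of Theorem B}\label{S5}

Fix $r\ge25$ and a singularity type of finite type over $\mathbb Z$. We carry the singularity from a surface $S$ to a curve $Z\subset S$, then to a triple covering $Y\to Z$, and finally to a double covering $X\to Y$.

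Below, $R$ is a local Artin $\CC$-algebra and $R'\to R$ is a small extension with kernel $\CC$. We write $\Hilb_Z$ for the functor of deformations of $Z$ in $\PP^r$. The first step is the slicing argument of Fantechi--Pardini \cite{FP96} and Vakil \cite{Vak06}. We include it because we need property (b).

\begin{lemma}\label{Z}
There is a curve $Z\subset\PP^5\subset\PP^r$ of even degree such that
\begin{enumerate}
\item[(a)] $\Hilb_Z$ has the given singularity type;
\item[(b)] for every deformation $Z_R\subset\PP^r_R$, the map $H^0(\OO_{Z_R}(1))\to H^0(\OO_Z(1))$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1 and \S4]{Vak06} there is a smooth projective surface $S$, with $\omega_S$ very ample and $H^1(\OO_S)=0$, such that $\Def(S)$ has the given type. Embed $S$ in $\PP^5$ by six general sections of $\omega_S^2$. Choose $m$ so large that $H^1(N_{S/\PP^r}(-m))=H^1(\OO_S(1-m))=0$. Let $Z\in|\OO_S(m)|$ be smooth; its degree is even. Let $\mathrm{Fl}$ be the functor of flags $Z_R\subset S_R\subset\PP^r_R$.

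Since $H^1(\OO_S)=0$, every such flag has $\OO_{S_R}(1)\cong\omega_{S_R}^2$ and $\OO_{S_R}(Z_R)\cong\omega_{S_R}^{2m}$. These bundles extend to any lifting of $S_R$, and by Kodaira vanishing so do all their sections. Hence $\mathrm{Fl}\to\Def(S)$ is smooth.

Now take a flag over $R$ and a lifting $Z_{R'}$ of $Z_R$. Liftings of $S_R$ that contain $Z_{R'}$ exist locally, because local equations of $S_R$ can be lifted inside the ideal of $Z_{R'}$. They form a torsor under $N_{S/\PP^r}(-m)$, so a global one exists. Hence $\mathrm{Fl}\to\Hilb_Z$ is smooth, which proves (a).

In particular every $Z_R$ lies on some $S_R$. A section of $\OO_Z(1)$ extends first to $S$ and then to $S_R$, which proves (b).
\end{proof}

Put $N=N_{Z/\PP^r}$. For a covering $\psi:Y\to Z$ put $\Lambda=\psi^*\OO_Z(1)$, and let $f:Y\to\PP^r$ be the composite map. Let $\Def(f)$ be its deformation functor, with varying source. An element of $\Def(f)(R)$ is a deformation $(Y_R,\Lambda_R,x_0,\dots,x_r)$ of the curve, the line bundle and the coordinate sections.

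\begin{lemma}\label{Y}
Assume that $H^0(\psi^*N)=H^0(N)$.
\begin{enumerate}
\item[(a)] Every deformation of $f$ factors through a unique deformation of $Z$, and the resulting morphism $\Def(f)\to\Hilb_Z$ is smooth.
\item[(b)] Take an element of $\Def(f)(R)$ and any lifting $(Y',\Lambda')$ of $(Y_R,\Lambda_R)$ to $R'$. Let $o_i\in H^1(\Lambda)$ be the obstruction to lifting $x_i$. Then the image of $(o_i)$ under $H^1(\Lambda)^{r+1}\to H^1(\psi^*N)$ lies in $\psi^*H^1(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on the length of $R$, assume that $f_R$ factors through $Z_R$. Over the members of an affine covering of $Z$, choose liftings $Z_\alpha$ of $Z_R$ and liftings $f_\alpha$ of $f_R$ to $Y'$. Pulling back the ideal of $Z_\alpha$ by $f_\alpha$ gives a local section $n_\alpha$ of $\psi^*N$. It vanishes if and only if $f_\alpha$ factors through $Z_\alpha$. On overlaps,
\[
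n_\alpha-n_\beta=[f_\alpha-f_\beta]-\psi^*[Z_\alpha-Z_\beta],
\]
where the brackets denote the difference sections of $\psi^*N$ and of $N$. The cocycle $[f_\alpha-f_\beta]$ represents the image of $(o_i)$, which proves (b).

Suppose now that the $f_\alpha$ are the restrictions of a global lifting. There is exactly one choice of each $Z_\alpha$ for which $n_\alpha$ has trace zero. For this choice the $Z_\alpha$ glue, and the $n_\alpha$ glue to a section of $\psi^*N$ of trace zero. This section vanishes by hypothesis, which completes the induction. The morphism in (a) is smooth because the obstruction to lifting $Y_R\to Z_R$ over a given $Z_{R'}$ lies in the cokernel of $H^1(T_Y)\to H^1(\psi^*T_Z)$, which is zero.
\end{proof}

\begin{proof}[\bf Proof of Theorem B]
Let $Z$ be as in Lemma \ref{Z}, and put $\delta=3\deg Z$. Since $\delta$ is even, the equation
\[
d=2g+2-4\gamma+2\delta
\]
defines an integer $\gamma$. For $c_0\ge2\delta+2$, the inequalities of the theorem give
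\begin{equation}\label{gamma}
g\ge10\gamma,\qquad(r-1)\gamma\ge2g+c_0,\qquad\gamma\ge c_0/4 .
\end{equation}
We take $c_0$ large in terms of $Z$ and $r$; then $\gamma$ is large as well.

\emph{Step 1. The curve $Y$ and a space of relations.}

Choose a triple covering $\psi:Y\to Z$ with $g(Y)=\gamma$. By \eqref{CS}, $H^0(\psi^*G)=H^0(G)$ for any fixed effective line bundle $G$ on $Z$. The bundle $N$ embeds in a direct sum of such line bundles. Hence
\[
H^0(\Lambda)=H^0(\OO_Z(1)),\qquad H^0(\psi^*N)=H^0(N).
\]
By Lemmas \ref{Z} and \ref{Y}, $\Def(f)$ has the given singularity type. By Lemma \ref{TC}(c), the bundle $A=\omega_Y\otimes\Lambda^\vee$ has property $(T_{17})$.

Let $x_0,\dots,x_r\in H^0(\Lambda)$ be the coordinate sections, with $x_6=\dots=x_r=0$. Write $N=N_0\oplus\OO_Z(1)^{r-5}$, where $N_0=N_{Z/\PP^5}$. By Serre duality,
\[
H^1(\psi^*N)^\vee=H^1(\psi^*N_0)^\vee\oplus H^0(A)^{r-5}\subset H^0(A)^{r+1},
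\]
and every element $(t_i)$ of this subspace satisfies
\begin{equation}\label{rel}
\sum x_it_i=\sum x_i't_i=0 .
\end{equation}
Let $K_0\subset H^1(\psi^*N_0)^\vee$ be the annihilator of $\psi^*H^1(N_0)$, and put $K=K_0\oplus H^0(A)^{r-5}$. By the Riemann--Roch theorem and \eqref{gamma},
\begin{equation}\label{dimK}
\dim K\ge(r-1)(\gamma-1)-3\deg N-h^1(N_0)\ge2g-2 .
\end{equation}

We claim that, in the situation of Lemma \ref{Y}(b),
\begin{equation}\label{orth}
\sum\langle o_i,t_i\rangle=0\qquad\text{for all }(t_i)\in K .
\end{equation}
For $K_0$ this is Lemma \ref{Y}(b). It remains to see that $o_i=0$ for $i\ge6$. By Lemmas \ref{Y}(a) and \ref{Z}(b), the map $H^0(\Lambda_R)\to H^0(\Lambda)$ is surjective. By base change its kernel is $\mathfrak m_RH^0(\Lambda_R)$, and this kernel contains the deformed sections $x_i$ with $i\ge6$. The obstruction map $H^0(\Lambda_R)\to H^1(\Lambda)$ is $R$-linear, and its target is killed by $\mathfrak m_R$. This proves the claim.

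\emph{Step 2. The curve $X$.}

Choose a line bundle $E$ of degree $g-2\gamma+1$ on $Y$ and a reduced divisor in $|E^2|$. Let $\varphi:X\to Y$ be the associated double covering and $\iota$ its involution. Put $F=\Lambda\otimes E$ and $L=\varphi^*F$. Then $X$ has genus $g$, $\deg L=d$ and $M=\varphi^*A$.

By \eqref{gamma}, $\deg F>8\gamma>2\deg A+4\gamma-3$. Thus $H^1(F)=0$, and $H^0(M)=H^0(A)$ by \eqref{double}. Moreover $h^0(F)\ge h^0(A)+r$ and $\chi(F\otimes P^1(A))=2g-2$. The space $K$ contains $r-5\ge20$ summands and satisfies \eqref{dimK}. By Proposition \ref{gauss}, the map $\nu_\sigma$ has rank $2g-2$ on $K$ for general $\sigma\in H^0(F)^{r+1}$. Put
\[
s_i=yx_i+\sigma_i\in H^0(L).
\]

These sections are linearly independent, and they embed $X$. Indeed, let $\zeta\subset X$ be a subscheme of length $2$. If $\zeta$ is not a fibre of $\varphi$, then $H^0(F)\to H^0(L|_\zeta)$ is surjective. If $\zeta$ is the fibre over $q$, then $s$ embeds $\zeta$ unless $(\sigma_i(q))$ is proportional to the nonzero vector $(x_i(q))$. In both cases, failure to embed $\zeta$ is a condition of codimension $r>2$ on $\sigma$. So a general $\sigma$ gives a point $[X]\in\I$.

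Let $\Sigma_L=P^1(L)^\vee\otimes L$ be the Atiyah bundle, an extension of $T_X$ by $\OO_X$. The space $H^1(\Sigma_L)$ has dimension $4g-3$ and is dual to the target of $\mu_s$. The involution acts on $L=\varphi^*F$, and hence on $H^1(\Sigma_L)$. We claim that
\begin{equation}\label{perp}
\mu_s(K)^\perp=H^1(\Sigma_L)^\iota .
\end{equation}
By \eqref{rel}, the terms $yx_i$ contribute nothing to $\mu_s$ on $K$. So $\mu_s(K)=\mu_\sigma(K)$, and this space has dimension $2g-2$. The $\sigma_i$ are invariant, while $H^0(M)$ is dual to $H^1(L)=y\,H^1(\Lambda)$ and is therefore anti-invariant. Hence $\mu_s(K)$ is anti-invariant and annihilates $H^1(\Sigma_L)^\iota$. Finally,
\[
\dim H^1(\Sigma_L)^\iota=\dim H^1(T_X)^\iota+\dim H^1(\OO_X)^\iota=(2g-1-\gamma)+\gamma=2g-1 .
\]
The two dimensions add up to $4g-3$, which proves \eqref{perp}.

\emph{Step 3. Comparison of deformations.}

Let $\Def^\iota$ be the functor of deformations $(X_R,L_R,s_R)$ of $(X,L,s)$ together with an extension of $\iota$ to $(X_R,L_R)$. By \eqref{double}, such an object is the same as an element $(Y_R,\Lambda_R,x_i)$ of $\Def(f)(R)$ together with deformations of $E$, of the section of $E^2$ defining the branch divisor, and of the sections $\sigma_i$. Since $H^1(E^2)=H^1(F)=0$, the morphism $\Def^\iota\to\Def(f)$ is smooth.

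It remains to prove that $\Def^\iota\to\Hilb_X$ is smooth. Take an element of $\Def^\iota(R)$ and a lifting $(X',L',s')$ of $(X_R,L_R,s_R)$ to $R'$. We must show that the involution extends to $(X',L')$.

The liftings of $(X_R,L_R)$ to $R'$ form a torsor under $H^1(\Sigma_L)$. Those to which the involution extends exist, by the description above, and they form one orbit of $H^1(\Sigma_L)^\iota$. Let $(X'',L'')$ be one of them, and let $v\in H^1(\Sigma_L)$ be its difference from $(X',L')$. The sections $s_R$ lift to $L'$. So the obstruction to lifting the $i$-th of them to $L''$ is, up to sign, the class $v\cdot s_i\in H^1(L)$ obtained by pairing $v$ with $j(s_i)$; see \cite[\S3.3]{Ser06}.

On the other hand $H^1(L)=y\,H^1(\Lambda)$, and the same obstruction is the obstruction $o_i$ to lifting $x_i$ on the quotient $X''/\iota$. By \eqref{orth}, for every $t=(t_i)\in K$,
\[
\langle v,\mu_s(t)\rangle=\sum\langle v\cdot s_i,t_i\rangle=\pm\sum\langle o_i,t_i\rangle=0 .
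\]
By \eqref{perp}, $v$ is invariant, so the involution extends to $(X',L')$.

We have obtained smooth morphisms
\[
\Hilb_X\longleftarrow\Def^\iota\longrightarrow\Def(f)\longrightarrow\Hilb_Z .
\]
Therefore $\I$ has the given singularity type at $[X]$.
\end{proof}

\begin{coro}\label{threshold}
Fix $r\ge25$ and a real number $\alpha$. The disjoint union of the schemes $\I$ with $d\ge\max\{g+r,\alpha g\}$ satisfies Murphy's law if $\alpha<2-\frac8{r-1}$. The disjoint union of the schemes $\I$ with $d\ge\alpha g$ does not satisfy it if $\alpha>2-\frac8{r-1}$.
\end{coro}

\begin{proof}
The first claim follows from Theorem B with $g$ large, because $\frac85<2-\frac8{r-1}$.

Let $\alpha>2-\frac8{r-1}$. All but finitely many pairs $(d,g)$ with $d\ge\alpha g$ satisfy either \eqref{range} or $d\ge2g-1$, and in the latter case $\I$ is smooth. By Theorem A(iii) there is thus an integer $n$ such that no point of the union lies on more than $n$ generically smooth components. Consider the union of $n+1$ independent coordinate subspaces of an affine space, of distinct positive dimensions. A germ with the same singularity type as its origin is reduced and has $n+1$ formal branches of distinct dimensions. These branches lie on $n+1$ distinct generically smooth components. So this type does not occur.
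\end{proof}

\begin{remark}\rm
We do not claim that the bounds $r\ge25$ and $g\ge10r$ are optimal. For a given $r$, the second one excludes only finitely many pairs $(d,g)$ with $d\le2g-2$. The slope at which Murphy's law sets in for $r<25$ is not determined here.
\end{remark}

\end{document}
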